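\documentclass[11pt]{amsart}
\usepackage{mathrsfs,amsthm,amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\id}{\mathrm{id}}
\newcommand{\C}{{\mathscr C}}
\newcommand{\D}{{\mathscr D}}
\newcommand{\OO}{{\mathscr O}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\NN}{{\mathbb N}}

\title{Locally maximal clones on a countable set}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 08A40; secondary 03C35}
\keywords{local clones, maximal clones, oligomorphic clones, polymorphisms, cocycles}

\begin{document}

\begin{abstract}
Let $X$ be a countably infinite set. We determine the locally maximal clones on $X$ whose invariant relations of each arity satisfy the descending chain condition. In particular, we obtain the analogue of Rosenberg's theorem for oligomorphic clones. There are twelve families. Besides the infinite versions of Rosenberg's relations, they come from graphs, dense orders, simplicial cocycles, Hamming spaces and trees. Without the chain condition, every locally maximal clone missing from the list is given by a weak form of one of three of these families.
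\end{abstract}
\maketitle

\section{Introduction}

\subsection{Local clones}
Fix a countably infinite set $X$, and let $\OO$ be the set of finitary operations on $X$. A \emph{clone} is a subset of $\OO$ that contains the projections and is closed under composition. It is \emph{local} iff it contains every operation that can be interpolated by its members on each finite set. The dual atoms of the lattice of local clones are called \emph{locally maximal}.

For a nonempty finitary relation $\rho$, the clone $\Pol\rho$ consists of the homomorphisms $(X,\rho)^n\to(X,\rho)$, $n\geq1$. If $\C\subseteq\Pol\rho$, we call $\rho$ an \emph{invariant} of $\C$. A relation is \emph{trivial} iff it is defined by a possibly empty conjunction of equalities. The following is standard; see \cite{Rom77,Sze86}.

\begin{fact}\label{F:galois}
The clone $\Pol\rho$ is local, and it equals $\OO$ iff $\rho$ is trivial. Every local clone other than $\OO$ has a nontrivial invariant.
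\end{fact}

Hence \emph{a locally maximal clone equals $\Pol\sigma$ for each of its nontrivial invariants $\sigma$}. We use this constantly.

\subsection{Maximal and locally maximal clones}
On a finite set all clones are local, and Rosenberg \cite{Ros70} found the maximal ones. They are given by bounded orders, prime permutations, equivalence relations, and affine, central and regular relations. The corresponding problem for infinite sets was taken up by Rosenberg and Schweigert \cite{RS82}.

Rosenberg and Szab\'o \cite{RSz84} gave a system of relations such that every proper local clone preserves one of them. One part of their system yields locally maximal clones. The other part consists of five kinds of binary relations, one kind of ternary relations, and the totally reflexive and symmetric relations of arity at least three that are not locally central. The search for the locally maximal clones was continued in \cite{RS00}; see also the survey \cite{GP08}.

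To our knowledge no complete list has been obtained, even for the \emph{oligomorphic} clones of \cite{BC07}. These contain a permutation group with finitely many orbits on each $X^n$, and the local ones are the polymorphism clones of $\omega$-categorical structures. We give the list for a larger class. Call a clone \emph{artinian} iff for no $n$ it has an infinite strictly descending chain of $n$-ary invariants. An oligomorphic clone has only finitely many $n$-ary invariants, so it is artinian.

\subsection{The list}
We need four definitions.

A \emph{S\l upecki relation} is a nontrivial relation of arity $h\geq2$ which is totally reflexive (it contains all non-injective tuples) and totally symmetric. We write $H=\{1,\dots,h\}$, and regard $H$ as a structure with the relation consisting of all non-injective $h$-tuples.

Let $h\geq3$. A \emph{cocycle} on a set $Y$, with values in an abelian group, is the simplicial coboundary $Y^h\ni t\mapsto c(\partial t)$ of an alternating function $c$ on $Y^{h-1}$. An example is the function $\sgn$ on $H^h$, the sign of a permutation, extended by $0$. Let $k$ be a prime field. Finite sets with a $k$-valued cocycle can be amalgamated, since the union of two simplices has no cohomology in degree $h-1$. Let $(B,\beta)$ be their Fra\"iss\'e limit, and let $B_{h,k}$ be the set $B$ with the relation $\beta=0$.

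For a ternary relation $\rho$, a set $D$ is \emph{convex} iff $x,z\in D$ and $\rho(x,y,z)$ imply $y\in D$. Let $N$ be the set $\NN$ with the relation $(x=z\Rightarrow y=x)$. The nonempty convex subsets of the Hamming space $N^m$ are the products of singletons and copies of $\NN$.

For an ultrametric $d$ on $X$ with rational values, put
$$\tau_d=\{(x,y,z): x=y\text{ or }d(x,y)<d(x,z)\}.$$
A \emph{ladder} for a ternary relation $\rho$ over a finite set $F$ is a family $(w_q)_{q\in\Q_{>0}}$ such that $\rho(u,v,w_r)$ for all $r$ and all $u,v\in F\cup\{w_q:q<r\}$. A triple $(a,b,c)$ is \emph{dense} iff $c=w_1$ for some ladder over $\{a,b\}$.

\begin{thm}\label{T:main}
The clone $\Pol\rho$ is locally maximal for every relation $\rho$ of one of the following types. Conversely, every artinian locally maximal clone on $X$ is of this form.
\begin{enumerate}
\item A nonempty proper subset of $X$.
\item The graph of a permutation whose cycles all have the same prime length.
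\item A loopless undirected graph in which every finite set has a common neighbour.
\item A dense strict partial order in which every finite set has a strict upper and a strict lower bound.
\item A nontrivial equivalence relation.
\item A partial order in which every finite set has an upper and a lower bound.
\item The relation $x+u=y+z$ of a vector space over a prime field.
\item A S\l upecki relation of arity $h\geq 2$ such that for every finite $F$ there is $c$ with $\{c\}\times F^{h-1}\subseteq\rho$.
\item A relation of arity $h\geq3$ such that every finite set lies in a finite set $S$ on which $\rho$ is the preimage of the relation of $H^m$ under a surjection $S\to H^m$, for some $m\geq1$.
\item A relation $\rho\neq X^h$, $h\geq3$, such that for some prime field $k$:
\begin{itemize}
\item[(a)] $\rho$ is an intersection of zero sets of $k$-valued cocycles;
\item[(b)] every finite set lies in the image of a homomorphism from a finite power of $B_{h,k}$.
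\end{itemize}
\item A ternary relation such that:
\begin{itemize}
\item[(a)] singletons are convex, and $\rho(x,y,z)$ holds iff $y$ lies in every convex set containing $x$ and $z$;
\item[(b)] every finite set lies in the image of a homomorphism from a finite power of $N$.
\end{itemize}
\item A ternary relation which has a ladder over every finite set, and which is the intersection of the nonempty family of all $\tau_d$ containing its dense triples.
\end{enumerate}
\end{thm}

\begin{cor}
The locally maximal oligomorphic clones are exactly the clones $\Pol\rho$ where $\rho$ is in this list and $(X,\rho)$ is $\omega$-categorical.
\end{cor}

Examples of types (3) and (4) are the random graph and $(\Q,<)$. The simplest example of type (10) is $B_{3,\mathbb F_2}$, the generic two-graph. The structure $N$ is of type (11); its clone is among those classified in \cite{BCP10}. For type (12), take $\tau_d$ on the finite subsets of $\Q_{>0}$, where $d(x,y)$ is the largest element of the symmetric difference.

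Types (1), (2) and (5)--(8) go back to \cite{RS82,RSz84}. We include their short proofs, and we claim no priority for other individual examples. The point of Theorem~\ref{T:main} is that the list is complete. We do not know whether the chain condition can be dropped. Theorem~\ref{T:general} says what we can prove without it.

\subsection{Notation}
The letters $\C,\D$ denote local clones. Tuples $u_1,\dots,u_m\in X^n$ \emph{generate} $t\in X^n$ iff $t=f(u_1,\dots,u_m)$ for some $f\in\C$. The $n$ points of $X^m$ to which $f$ is applied here are the \emph{rows}. A directed union of invariants is an invariant. So is a nonempty relation defined from invariants by conjunction and existential quantification, even with infinitely many variables. For binary $\rho$, we write $\rho^j$ for the $j$-fold relational product.

\section{Clones without constants}

\subsection{What the chain condition is for}
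The chain condition enters only through the next lemma.

\begin{lem}\label{L:compact}
Let $\rho$ be an invariant of an artinian clone. Let $U$ be a countable structure of the same signature as $(X,\rho)$, let $u\in U^n$ be injective, and let $E\subseteq X^n$ be any set. If every finite substructure containing $u$ has a homomorphism to $(X,\rho)$ that sends $u$ into $E$, then so does $U$.
\end{lem}
\begin{proof}
Enumerate $U$, starting with $u$. For $j\geq i$, restrict the homomorphisms defined on the first $j$ points to the first $i$ points. This gives invariants $Q_{i,j}\subseteq X^i$. They decrease with $j$, so they eventually equal some $Q_i$. Now $Q_n$ meets $E$, and every tuple in $Q_i$ extends to one in $Q_{i+1}$.
\end{proof}

\subsection{Permutations, graphs and dense orders}

\begin{lem}\label{L:binary}
Suppose that $\C\neq\OO$ has no nontrivial unary invariant, and that no nontrivial invariant contains a constant tuple. Then $\C$ has a nontrivial binary invariant.
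\end{lem}
\begin{proof}
Let $\sigma$ be a nontrivial invariant of least arity $n$, and suppose $n\geq3$. By minimality, the projection of $\sigma$ to its first two coordinates is $X^2$. Identifying these coordinates therefore gives a nonempty relation, which is trivial by minimality. So $\sigma$ contains a constant tuple, a contradiction.
\end{proof}

\begin{lem}\label{L:noconst}
Let $\C$ be locally maximal, and suppose that it omits a constant operation. Then $\C=\Pol\rho$, where $\rho$ is of type (1), (2) or (3), or $\rho$ is an acyclic digraph in which every finite set has a common successor and a common predecessor. In the last case, if $\C$ is artinian, $\rho$ can be chosen of type (4).
\end{lem}
\begin{proof}
Assume that there is no nontrivial unary invariant. An invariant containing one constant tuple then contains all of them, and so is trivial by our hypothesis. Let $\rho$ be any nontrivial binary invariant; one exists by Lemma~\ref{L:binary}.

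The relations ``$x_1,\dots,x_n$ have a common successor'' contain the constant tuples, so they are trivial. If the binary one is $X^2$, then all of them are full. Otherwise every point has a unique predecessor. The same holds with the arrows reversed. Unique predecessors together with common predecessors would produce a loop, and likewise for successors. So either $\rho$ is the graph of a permutation $\pi$, or all finite sets have common successors and predecessors.

In the first case each power of $\pi$ is the identity or has no fixed point, so all cycles have the same length $n\leq\infty$. If $n$ is not prime, let $j>1$ be a proper divisor of $n$, with $j=2$ if $n=\infty$. The map that equals $\pi^j$ on one cycle of $\pi^j$, and the identity elsewhere, commutes with $\pi^j$ but not with $\pi$. This contradicts maximality, so we have type (2).

Assume now that the second case holds for all nontrivial binary invariants. If one of them has a $2$-cycle, its symmetric part is of type (3). Otherwise $\rho$ is acyclic. Indeed, a power of $\rho$ with a loop is trivial and is not equality, so it and all later powers are $X^2$. The last power different from $X^2$ would then have a $2$-cycle.

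Every finite linear order maps homomorphically to $(X,\rho)$. If $\C$ is artinian, so does $(\Q,<)$ by Lemma~\ref{L:compact}. The images of $(0,1)$ under these homomorphisms form an invariant $\sigma\subseteq\rho$ with $\sigma\subseteq\sigma^2$. The increasing union $\bigcup_j\sigma^j$ is then an invariant of type (4).
\end{proof}

\begin{lem}\label{L:max14}
Relations of types (1)--(4) have locally maximal clones.
\end{lem}
\begin{proof}
Let $\C=\Pol\rho$. For type (1), a clone $\D\supsetneq\C$ contains a constant $c\notin\rho$. Every operation has the form $g(x_1,\dots,x_n,c)$ with $g\in\C$, so $\D=\OO$.

For the other types, call two points of $X^n$ \emph{linked} iff they are adjacent, comparable, or in the same orbit, as appropriate. Any map into $X$ from a finite set $Y\subseteq X^n$ of pairwise unlinked points extends to a member of $\C$:
\begin{itemize}
\item For type (2), extend it equivariantly.
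\item For type (3), extend it point by point, using common neighbours.
\item For type (4), map $X^n$ strictly monotonically to $\Q$ so that exactly $Y$ goes to $0$. Then embed $\Q_{<0}$ below the prescribed values and $\Q_{>0}$ above them.
\end{itemize}
Similarly, any pair in $\rho$ is sent to any other by a unary member of $\C$.

Let $\C\subseteq\D\neq\OO$. Distinct points that agree in some coordinate are unlinked. So an invariant of $\D$ containing a constant tuple is trivial. There is also no nontrivial unary invariant. By Lemma~\ref{L:binary}, $\D$ has a nontrivial binary invariant $\sigma$. The two rows of any finite list of pairs from $\sigma$ must be linked. Hence $\sigma$ is $\rho$, its converse, or, for type (2), a nonidentity power of $\rho$. In each case $\D\subseteq\Pol\sigma=\C$.
\end{proof}

\section{S\l upecki relations}

In this section $\rho$ is a S\l upecki relation of arity $h$. An $h$-tuple is \emph{good} iff it belongs to $\rho$, and \emph{bad} otherwise. Any operation whose values are entries of one good tuple preserves $\rho$.

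\subsection{Four families}

\begin{lem}\label{L:maxslup}
Relations of types (5), (8), (9) and (10) have locally maximal clones.
\end{lem}
\begin{proof}
Let $\C=\Pol\rho\subsetneq\D$. Some $f\in\D$ sends good tuples to a bad tuple $t$. Let $T$ be the set of entries of $t$. Composing $f$ with operations whose values lie in those good tuples, we see that $\D$ contains every operation with range in $T$. To obtain $\D=\OO$, it therefore suffices to generate an arbitrary tuple $(x_1,\dots,x_n)$ in $\C$ from $T$-valued tuples.

For types (5) and (8), take all $T$-valued $n$-tuples. Any $h$ distinct rows are bad in some coordinate. Send the $j$-th row to $x_j$. For type (5), extend this map so that it is constant on classes. For type (8), send all other points to an element $c$ provided for $F=\{x_1,\dots,x_n\}$.

For type (9), K\"onig's lemma gives a homomorphism $r:X\to H$ that is bijective on $T$. Take $\varphi:S\to H^m$ as in the definition, with all $x_j\in S$. For $l\leq m$ choose $u_l\in T^n$ with $r(u_{l,j})=\varphi_l(x_j)$ for all $j$. Add further $T$-valued tuples to make the rows distinct. There is an $S$-valued operation $f$ which sends the $j$-th row to $x_j$ and satisfies $\varphi_l(f(y))=r(y_l)$ for all $y$ and $l$. It preserves $\rho$.

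For type (10), note first that every cocycle on a finite set $U$ has the form
\begin{equation}\label{E:sum}
\sum_{\chi:U\to H}a_\chi\,\sgn\circ\chi .
\end{equation}
Indeed, if $\chi$ maps an $(h-1)$-set bijectively onto $\{1,\dots,h-1\}$ and everything else to $h$, then $\sgn\circ\chi$ is, up to sign, the coboundary of the indicator of that set.

Choose a cocycle $\varphi$ on $X$ which vanishes on $\rho$ and has $\varphi(t)=1$, and identify $T$ with $H$. Let $U\subseteq B$ be finite, write $\beta|_U$ as in \eqref{E:sum}, and let $M$ be the set of maps $U\to T$. The cocycle $\sum a_\chi\,\varphi\circ\mathrm{pr}_\chi$ on $X^M$ vanishes on the product relation. On the points $(\chi(u))_{\chi\in M}$, $u\in U$, it is a copy of $\beta|_U$. By the extension property of $(B,\beta)$, some homomorphism $X^M\to B_{h,k}$ sends each of these points to the corresponding $u$. By (b), the $x_j$ lie in the image of a homomorphism $g:B_{h,k}^m\to X$. Apply the preceding construction in each of the $m$ coordinates and compose with $g$.
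\end{proof}

\subsection{Centres and exchange}

\begin{defn}
For $h\geq2$, a clone is \emph{$h$-ample} iff every finite tuple is generated by tuples with at most $h$ distinct entries.
\end{defn}

\begin{lem}\label{L:ample}
A clone is $h$-ample iff it preserves no S\l upecki relation of arity greater than $h$.
\end{lem}
\begin{proof}
Such a relation contains all tuples with at most $h$ distinct entries, so it is an obstruction. Conversely, let $n$ be least such that these tuples do not generate $X^n$. The $n$-ary relation they generate is a S\l upecki relation, and $n>h$.
\end{proof}

For the rest of the section, assume that $\C=\Pol\rho$ is locally maximal.

\begin{lem}\label{L:unique}
Let $\sigma$ be a totally reflexive and symmetric invariant of $\C$ of arity $n$. If $n>h$, or if $n=h$ and $\sigma$ contains a bad tuple, then $\sigma=X^n$. In particular, $\C$ is $h$-ample.
\end{lem}
\begin{proof}
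In both cases there is a bad tuple $t$ whose set $T$ of entries satisfies $T^n\subseteq\sigma$. Choose good tuples with pairwise distinct rows, and a $T$-valued operation sending them to $t$. It preserves $\sigma$ but not $\rho$. So $\sigma$ is trivial, and hence full.
\end{proof}

The next step is taken from the finite case \cite{Ros70,Qua81}. For $n\geq h$, let $\rho_n$ consist of the $n$-tuples whose set $F$ of entries has some $c$ with $\{c\}\times F^{h-1}\subseteq\rho$. Then $\rho_h\supseteq\rho$. If $\rho_h\neq\rho$, induction and Lemma~\ref{L:unique} show that all $\rho_n$ are full, so $\rho$ is of type (8). Otherwise the following exchange property holds, where a \emph{face} is obtained by omitting one entry.
\begin{itemize}
\item[(E)] If $h$ of the faces of an $(h+1)$-tuple are good, so is the remaining one.
\end{itemize}
For $h=2$ this means type (5). From now on we assume (E) and $h\geq3$.

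\subsection{Which coordinates make a tuple bad}
A map from a product of sets to $X$ is \emph{admissible} iff it sends every $h$-tuple that is non-injective in each coordinate to a good tuple. This property persists when coordinates are grouped into blocks. Since $\C$ is $h$-ample, every finite subset of $X$ lies in the image of an admissible map $H^m\to X$ of the form $f(j_1,\dots,j_m)$, with $f\in\C$ and $j_l:H\to X$.

\begin{lem}\label{L:twothree}
Let $G:Y\times Z\to X$ be admissible, let $y\in Y^h$ and $z\in Z^h$, and let $y^0\in Y^h$ and $z^0\in Z^h$ be constant tuples.
\begin{itemize}
\item[(i)] If $z$ is non-injective, then $G(y,z)$ is good iff $G(y,z^0)$ is.
\item[(ii)] If two of $G(y,z^0)$, $G(y^0,z)$, $G(y,z)$ are good, so is the third.
\end{itemize}
\end{lem}
\begin{proof}
(i) Let $z'$ arise from $z$ by replacing $z_l$ with another entry $c$ of $z$. Append the point $(y_l,c)$ to $(y,z)$. Up to order, two faces are $(y,z)$ and $(y,z')$. All others are non-injective in both coordinates. By (E), $G(y,z)$ is good iff $G(y,z')$ is. These moves and their inverses connect all non-injective tuples, because $h\geq3$.

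(ii) Append $(y_1,z_2)$ to $(y,z)$. A face containing the three points $(y_1,z_1)$, $(y_2,z_2)$, $(y_1,z_2)$ has a good image. By (i) and its symmetric version, the other three faces have good images exactly when the three given tuples are good. Apply (E).
\end{proof}

Put $H^+=H\cup\{*\}$, and let $p$ be $0$ or a prime. Call $t\in X^h$ \emph{$p$-cancellable} iff there is an admissible $g:H\times(H^+)^{p+1}\to X$ such that $g(i,*,\dots,*)=t_i$ and the following tuples are good:
$$\bigl(g(i,*,\dots,*,i,*,\dots,*)\bigr)_{i\in H}\qquad\text{and}\qquad\bigl(g(i,i,\dots,i)\bigr)_{i\in H}.$$
In the first tuple the second $i$ runs through all $p+1$ possible places. The $p$-cancellable tuples form a totally symmetric invariant. It contains $\rho$, as $g(i,z)=t_i$ shows. By Lemma~\ref{L:unique}, if one bad tuple is $p$-cancellable, then all tuples are.

\begin{lem}\label{L:regular}
If no bad tuple is $0$-cancellable, then $\rho$ is of type (9).
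\end{lem}
\begin{proof}
Let $g:H^m\to X$ be admissible, with an image $S$ that contains a given finite set and a bad tuple. For a tuple $t$ in $H^m$, let $t^j$ arise by keeping coordinate $j$ and making all others constant. If all $g(t^j)$ are good, then so is $g(t)$, by Lemma~\ref{L:twothree}(ii). Conversely, if $g(t)$ is good, splitting the coordinates into $j$ and the rest shows that $g(t^j)$ is $0$-cancellable, hence good.

By Lemma~\ref{L:twothree}(i) and symmetry, whether $g(t^j)$ is good depends only on $j$ and on whether $t$ is injective in coordinate $j$. So there is a nonempty set $J$ of coordinates such that $g(t)$ is bad iff $t$ is injective in some coordinate in $J$. Two points that differ in a coordinate in $J$ extend to such a tuple, so they have different images. Hence the projection $H^m\to H^J$ factors through the required surjection $S\to H^J$.
\end{proof}

\subsection{Cancellation produces cocycles}
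Assume now that some bad tuple is $0$-cancellable. If some bad tuple is $p$-cancellable for a prime $p$, fix such a prime. Otherwise put $p=0$. Let $k$ be the prime field of characteristic $p$.

Let $W$ be the set of sequences in $H^+$ with only finitely many entries different from $*$. The \emph{support} of $t\in W^h$ is the set of coordinates in which some entry of $t$ differs from $*$. Tuples $t,s$ with disjoint supports are called \emph{disjoint}, and $t\oplus s$ is their coordinatewise union. For a permutation $\pi$ of $H$, let $\pi_n\in W^h$ be the tuple with $\pi$ in coordinate $n$ and $*$ elsewhere.

\begin{lem}\label{L:W}
For every finite $F\subseteq X$ there is an admissible $G:W\to X$ with the following properties. For some $m$, the set $F$ lies in the image of $H^m\times\{*\}^\omega$. For every $t\in W^h$ there are arbitrarily late sets $A$ of $p+1$ coordinates such that $G$ sends each $t\oplus\id_n$, $n\in A$, and also $t\oplus\bigoplus_{n\in A}\id_n$, to good tuples.
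\end{lem}
\begin{proof}
Start with an admissible map on $H^m$ covering $F$, and extend it to $(H^+)^m$ by reading $*$ as $1$. By bookkeeping, it suffices to extend an admissible $g:Y\to X$, where $Y$ is a finite power of $H^+$, to $Y\times(H^+)^{p+1}$ so as to treat one tuple $t\in Y^h$.

By ampleness, we can write $g(y)=f(j_1(\lambda_1y),\dots,j_r(\lambda_ry))$ with $f\in\C$, $j_l:H\to X$ and $\lambda_l:Y\to H$. Let $g_l$ witness that the tuple $j_l$ is $p$-cancellable. For $z\in(H^+)^{p+1}$, let $z^l$ arise from $z$ by replacing each entry $i\in H$ with $\lambda_lt_i$. Put
$$G(y,z)=f\bigl(g_1(\lambda_1y,z^1),\dots,g_r(\lambda_ry,z^r)\bigr).$$
Then $G(y,*,\dots,*)=g(y)$. The required tuples are good, because in each argument of $f$ they take their entries from one good tuple.

The map $G$ is admissible with respect to the two blocks $Y$ and $(H^+)^{p+1}$. Let $(y,z)$ be an $h$-tuple that is non-injective in every single coordinate. Then $G(y,*,\dots,*)=g(y)$ is good. For constant $y^0$, the tuple $G(y^0,z)$ is good since the $g_l$ are admissible. So $G(y,z)$ is good by Lemma~\ref{L:twothree}(ii).
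\end{proof}

\begin{lem}\label{L:group}
For $G$ as above, there are an abelian group $\Gamma$ and weights $w_n\in\Gamma$ with the following properties.
\begin{itemize}
\item[(i)] If each coordinate of $t\in W^h$ is $H$-valued or constantly $*$, then $G(t)$ is good iff $\sum_n w_n\sgn(t^{(n)})=0$. Here $t^{(n)}$ is the $n$-th coordinate of $t$, and constant coordinates contribute $0$.
\item[(ii)] Every element of $\Gamma$ is a weight infinitely often.
\item[(iii)] $\Gamma$ embeds into a vector space over $k$.
\end{itemize}
\end{lem}
\begin{proof}
Call $t\in W^h$ good iff $G(t)$ is. By Lemma~\ref{L:twothree}, if two of $t$, $s$, $t\oplus s$ are good, so is the third. An \emph{inverse} of $t$ is a tuple $s$ disjoint from $t$ with $t\oplus s$ good.

Given a finite multiset of tuples, choose inverses of its members that are disjoint from one another and from all the members. Call the multiset \emph{null} iff the $\oplus$-sum of these inverses is good. This does not depend on the choice. Indeed, let $s,s'$ be inverses of $t$, with $t,s,s',u$ pairwise disjoint. The identity
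$$(u\oplus s)\oplus(t\oplus s')=(u\oplus s')\oplus(t\oplus s)$$
shows that $u\oplus s$ is good iff $u\oplus s'$ is. So inverses can be exchanged one at a time, and two choices can be compared through a third that is disjoint from both.

Consequently, if two of the multisets $M$, $M'$, $M+M'$ are null, so is the third. The same regrouping shows that $\{t,s\}$ is null when $s$ is an inverse of $t$. Identify $M$ with $M'$ iff $M+L$ and $M'+L$ are null for some $L$. The classes form an abelian group $\Gamma$, whose zero is the class of null multisets. Let $\omega(t)$ be the class of $\{t\}$. Then $\omega(t)=0$ iff $t$ is good, and $\omega(t\oplus s)=\omega(t)+\omega(s)$. Put $w_n=\omega(\id_n)$. Every element of $\Gamma$ has the form $-\omega(s)$, so (ii) follows from Lemma~\ref{L:W}.

For (i) it remains to show $\omega(\pi_n)=\sgn(\pi)w_n$. Choose distinct coordinates $n,n',n''$ such that $\id_n\oplus\id_{n'}$ and $\id_{n'}\oplus\id_{n''}$ are good. By total symmetry,
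$$\omega(\pi_n)=-\omega(\pi_{n'})=\omega(\pi_{n''})\quad\text{for all }\pi.$$
Let $a=\pi(1)$ and $b=\pi(2)$, and let $\pi'$ arise from $\pi$ by swapping these two entries. In the coordinates $n,n',n''$, consider the $h+1$ points
$$(a,a,b),\quad(b,b,b),\quad(b,a,a),\quad(\pi(i),\pi(i),\pi(i))\ \ (3\leq i\leq h).$$
Faces containing the first three points are good by admissibility. Omitting the third point gives the value $\omega(\pi_n)+\omega(\pi_{n'})=0$. Omitting the first gives $\omega(\pi'_{n'})+\omega(\pi'_{n''})=0$. By (E), the remaining face is good, that is, $\omega(\pi_n)+\omega(\pi'_{n''})=0$. So $\omega(\pi'_n)=-\omega(\pi_n)$. The same argument applies to any transposition, which proves (i).

If $p>0$, Lemma~\ref{L:W} gives $\omega(t)-(p+1)\omega(t)=0$ for all $t$, so $p\Gamma=0$. Let $p=0$, and suppose that $\gamma\in\Gamma$ has prime order $q$. Restrict $G$ to one coordinate of weight $\gamma$ and $q+1$ coordinates of weight $-\gamma$. This exhibits a bad $q$-cancellable tuple, contrary to the choice of $p$. So $\Gamma$ is torsion-free, and (iii) follows.
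\end{proof}

\begin{lem}\label{L:cocycle}
The relation $\rho$ satisfies (10)(a). If $\C$ is artinian, then $\rho$ is of type (10).
\end{lem}
\begin{proof}
By Lemmas~\ref{L:W} and~\ref{L:group}, on every finite set $\rho$ is the zero set of a cocycle with values in a vector space over $k$. So if $t$ is bad, then $\partial t$ is not a $k$-linear combination of boundaries of good tuples. Choose a linear functional $c$ that vanishes on those boundaries but not on $\partial t$. Its coboundary vanishes on $\rho$ but not on $t$. This proves (a).

Let $F$ contain a bad tuple, so that the resulting group has an element $\gamma\neq0$. Let $U\subseteq B$ be finite and write $\beta|_U$ as in \eqref{E:sum}. If $k=\Q$, rescale so that the $a_\chi$ are integers. Place the maps $\chi$ in distinct coordinates of weights $a_\chi\gamma$ and apply $G$. The resulting map $U\to X$ sends a tuple to a good one iff $\beta$ vanishes on it.

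Fix $t^0$ with $\beta(t^0)=1$. By Lemma~\ref{L:compact}, some homomorphism $B_{h,k}\to X$ sends $t^0$ to a bad tuple. The images of $t^0$ under all homomorphisms $B_{h,k}\to X$ form an invariant containing $\rho$. It is totally symmetric, since $(B,\beta)$ is homogeneous and isomorphic to $(B,-\beta)$. By Lemma~\ref{L:unique} it is $X^h$. Thus any $h$ points lie in a homomorphic image of $B_{h,k}$, and (b) follows from $h$-ampleness.
\end{proof}

\section{The remaining clones}

\subsection{Orders}
The following observation will be used several times. Suppose that $\C$ preserves no S\l upecki relation. Consider a property of finite sets such that, for each $n$, the $n$-tuples whose set of entries has the property form an invariant.
\begin{itemize}
\item[(B)] If all singletons and some two-element set have the property, then all finite sets do.
\end{itemize}
Indeed, by induction each of these relations is totally reflexive, hence full. In particular, (B) shows that any nontrivial partial order preserved by such a clone is of type (6).

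\begin{lem}\label{L:max6}
Relations of type (6) have locally maximal clones.
\end{lem}
\begin{proof}
Fix elements $0<1$ and let $\D\supsetneq\Pol(\leq)$. Composing a non-monotone member of $\D$ with monotone maps gives an operation that swaps $0$ and $1$. Together with the indicators of principal up-sets and the monotone Boolean functions, it interpolates every $\{0,1\}$-valued operation.

Any map from the unit vectors of $\{0,1\}^n$ to $X$ extends monotonically to $X^n$. To see this, send the points strictly above a unit vector to an upper bound of the values, and all remaining points to a lower bound. So $\{0,1\}$-valued tuples generate all tuples, and $\D=\OO$.
\end{proof}

\subsection{Rich clones}

\begin{defn}
A clone is \emph{rich} iff it contains all constants and preserves neither a S\l upecki relation nor a nontrivial partial order.

A ternary relation $R$ is a \emph{nearness} iff it contains all triples $(x,x,z)$, and $R(x,y,z)$ with $z\in\{x,y\}$ implies $x=y$. It is \emph{proper} iff it contains a triple with $x\neq y$.
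\end{defn}

Rich clones are $2$-ample, and clones above rich ones are rich. If a rich clone has no nontrivial binary invariant, it is \emph{$2$-transitive}: its unary members send any pair of distinct points to any pair. Conversely, a $2$-transitive $2$-ample clone with constants is rich.

Let $S$ be the invariant of $\C$ generated by all tuples $(x,x,y,y)$ and $(x,y,x,y)$. It consists of the tuples
$$\bigl(f(a,c),\,f(a,d),\,f(b,c),\,f(b,d)\bigr),$$
where $f\in\C$ and $a,b,c,d$ are vectors. Its projection $K_\C$ to the coordinates $1,2,4$ is generated by the triples $(x,x,y)$ and $(x,y,y)$. Borrowing a term from \cite{KK13}, we call $\C$ \emph{rectangular} iff $f(a,c)=f(b,d)$ always implies $f(a,d)=f(a,c)$. Equivalently, every fibre of a member of $\C$ is the product of its projections. Again equivalently, $K_\C(x,y,x)$ implies $y=x$.

\begin{lem}\label{L:2trans}
A rich clone is rectangular or $2$-transitive.
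\end{lem}
\begin{proof}
Let $\sigma$ be a nontrivial binary invariant; it is reflexive. The symmetric part of each $\sigma^j$ is trivial. If it were always equality, $\bigcup_j\sigma^j$ would be a nontrivial partial order. So there is a last power $\tau$ of $\sigma$ different from $X^2$. It is antisymmetric, and $\tau^2=X^2$.

Let $f(a,c)=f(b,d)$. Choose vectors $v,w$ with $a\,\tau\,v\,\tau\,b$ and $c\,\tau\,w\,\tau\,d$ coordinatewise. By antisymmetry, a fibre of $f$ that contains both ends of a $\tau$-path of length two contains its middle point. So the fibre of $(a,c)$ contains, in turn, $(v,w)$, $(a,w)$, $(v,d)$ and $(a,d)$.
\end{proof}

The passage to an abelian group in the next proof follows the familiar method of \cite{Gum79}.

\begin{lem}\label{L:criterion}
A rich clone $\C\neq\OO$ preserves a proper nearness or a relation of type (7).
\end{lem}
\begin{proof}
Assume that no invariant nearness is proper. It suffices to find an abelian group on $X$ whose relation $x+u=y+z$ is invariant. The equivalences $n(x-y)=0$ and $x-y\in nX$ are then invariant, hence trivial. So the group is a vector space over a prime field.

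\emph{Suppose first that $\C$ is rectangular.} Let $P$ be generated by the tuples $(x,x,y,y)$, $(x,y,x,y)$ and $(x,y,y,x)$. It is totally symmetric. It consists of the tuples $(f(p),f(q),f(r),f(p+q+r))$, where $f\in\C$, the points $p,q,r$ lie in a product of two-element sets, and the sum is taken modulo $2$.

By rectangularity, $P(x,x,x,u)$ implies $u=x$. So $\{(z,u,x):P(x,x,z,u)\}$ is a nearness, and hence $P(x,x,z,u)$ implies $z=u$. It follows that
$$\{(u,u',z):\exists x,y\ \ P(x,y,z,u)\wedge P(x,y,z,u')\}$$
is a nearness too, so $P(x,y,z,u)$ determines $u$ from $x,y,z$. By $2$-ampleness, any finitely many points are images of points of one such product under one $f\in\C$. So $P$ is the graph of a total operation that satisfies all identities of $x+y+z$ modulo $2$. This gives the group.

\emph{Suppose now that $\C$ is not rectangular.} Then it is $2$-transitive. Consider the three \emph{patterns} $(x,x,y)$, $(x,y,x)$, $(x,y,y)$. An invariant that contains one nonconstant triple of a pattern contains the whole pattern. Thus $K_\C$ contains all three patterns, and so equals $X^3$. Hence every invariant containing two patterns is $X^3$. An invariant containing exactly one pattern is a nearness up to the order of the variables, so it is trivial. In particular, $S(x,x,z,u)$ either implies $z=u$ or always holds.

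Assume that it implies $z=u$. Regard $S$ as a reflexive symmetric relation on pairs, and let $\Delta$ be its transitive closure, which is invariant. Then $\{(u,u',z):(z,u)\,\Delta\,(z,u')\}$ is a nearness. So each $\Delta$-class is the graph of a partial function. Since $K_\C=X^3$, the symmetries of $S$ show that any $x,y,z$ extend to a tuple $(x,y,z,u)\in S$. Hence these functions are total and $\Delta=S$.

These functions commute with one another, because $S$ is symmetric in its two middle coordinates. A commuting family of maps that sends any point to any other is a regular abelian permutation group. So $S$ is the relation $y-x=u-z$ of an abelian group.

It remains to refute the case that $S(x,x,z,u)$ always holds. Fix distinct $0,1\in X$. By $2$-transitivity, $\C$ contains a binary $f$ that acts as conjunction on $\{0,1\}$, as well as a negation. So $\C$ interpolates all Boolean functions. Let $\sigma$ be a nontrivial invariant of least arity $n\geq3$.

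If $n=3$, then $\sigma$ contains no pattern, so its triples are constant or injective. Its binary projections are $X^2$. The relation $\{(u,u',x):\exists y\ \sigma(x,y,u)\wedge\sigma(x,y,u')\}$ is a nearness. So $\sigma$ is the graph of an idempotent operation $x\cdot y$, which commutes with $f$. Choose $a$ with $0\cdot a=1$. Then
$$0=f(1,0)=f(0,0)\cdot f(a,0)=f(0,1)\cdot f(a,0)=f(1,1\cdot0)=f(1,1)\cdot f(1,0)=1\cdot0.$$
So $(1,0,0)\in\sigma$, a contradiction.

If $n\geq4$, all ternary projections of $\sigma$ are $X^3$. Given $i\neq j$, choose a third index $l$ and a tuple $t\in\sigma$ with $t_i\neq t_j=t_l$. Identifying the variables $j$ and $l$ gives a trivial relation. So $\sigma$ contains a $\{0,1\}$-valued tuple that differs at $i$ and $j$. Applying Boolean functions, we get $\{0,1\}^n\subseteq\sigma$. By $2$-transitivity and $2$-ampleness, $\sigma=X^n$, again a contradiction.
\end{proof}

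\begin{lem}\label{L:max7}
Relations of type (7) have locally maximal clones.
\end{lem}
\begin{proof}
Here $\C$ is the clone of affine maps. It is $2$-transitive and $2$-ample, and its invariants are subgroups. Let $\C\subseteq\D\neq\OO$. A subgroup containing $(a,b,c)$ and $(a,a,c)$ contains $(0,b-a,0)$, so $\D$ preserves no proper nearness. Hence it preserves a relation $\sigma$ of type (7). As $\sigma$ is a subgroup containing all $(x,x,z,z)$ and $(0,y,0,y)$, it contains $\rho$. Both relations are graphs of ternary operations, so $\sigma=\rho$.
\end{proof}

\subsection{Cycles lead to Hamming spaces}
Let $R$ be a nearness and $F$ a finite set. Following \cite{ASSU81}, join $x,y\in F$ by an undirected edge iff $R(x,y,z)$ for some $z\in F$. Call $R$ \emph{cyclic} iff this graph is connected for some $F$ with $|F|\geq2$. Call a set \emph{equilateral} for $\C$ iff every unary member of $\C$ is constant or injective on it.

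\begin{lem}\label{L:cyclic}
A rich clone that preserves a cyclic nearness is rectangular and has an equilateral set of size three.
\end{lem}
\begin{proof}
Let $F$ be of least size among the witnesses; then $|F|\geq3$. The image of $F$ under a unary member of $\C$ has a connected graph, so $F$ is equilateral.

By Lemma~\ref{L:2trans} we may assume $2$-transitivity. Let $f(a,c)=f(b,d)=p$, and pick distinct $x_1,x_2\in F$. Substituting unary operations into $f$ gives a binary $g\in\C$ with $g(x_1,x_1)=g(x_2,x_2)=p$ and $g(x_1,x_2)=f(a,d)$. As $F$ is equilateral, $g(z,z)=p$ for all $z\in F$. If $R(y,y',z)$ holds in $F$, then $R(g(x_1,y),g(x_1,y'),p)$. So $g(x_1,y)=p$ iff $g(x_1,y')=p$. By connectivity, $g(x_1,x_2)=p$.
\end{proof}

\begin{lem}\label{L:hamming}
A rich clone that preserves a cyclic nearness preserves a relation of type (11).
\end{lem}
\begin{proof}
Let $I(x,z)$ be the intersection of those fibres of unary members of $\C$ that contain $x$ and $z$. Let $\rho(x,y,z)$ mean $y\in I(x,z)$. Then (11)(a) holds. By rectangularity, each fibre of an operation in $\C$ is a product of fibres of unary members, and hence of convex sets. Applying this to $e\circ f$, for $f\in\C$ and unary $e\in\C$, shows that $\rho$ is invariant.

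Consider the pairs $(x,y)$ for which some $z$ satisfies $z\in I(x,y)$, $y\in I(x,z)$ and $x\in I(y,z)$. They form a reflexive symmetric invariant, which is not equality by Lemma~\ref{L:cyclic}. So any two distinct points lie in an equilateral set of size three.

Let $E$ be a finite equilateral set with $|E|\geq2$. By $2$-ampleness, $E=f[Y]$ for some $f\in\C$ and $Y\subseteq\prod_i\{a_i,b_i\}$. We may assume that $a_i\neq b_i$ and that both occur in $Y$. Complete each pair to an equilateral set $\{a_i,b_i,c_i\}$ of size three, and put $w=f(c)$. Let $e\in\C$ be unary.

If $e(w)=e(f(y))$ for some $y\in Y$, then $e\circ f$ is constant on $\prod_iI(c_i,y_i)\supseteq Y$. So $e$ is constant on $E$. In particular, $w\notin E$. If $e$ is constant on $E$, then $e\circ f$ is constant on $\prod_iI(a_i,b_i)$, which contains $c$. Thus $E\cup\{w\}$ is equilateral.

It follows that any two points lie in an infinite equilateral set, and such a set is a copy of $N$. Now $2$-ampleness gives (11)(b).
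\end{proof}

\begin{lem}\label{L:max11}
Relations of type (11) have locally maximal clones.
\end{lem}
\begin{proof}
Let $\C=\Pol\rho$. Any two points of $N^m$ lie in a homomorphic image of $N$, and a nonconstant homomorphism from $N$ is injective. So by (b), any two points of $X$ lie in an infinite set $E$ such that $\rho(u,v,w)$ for all $u,v,w\in E$ with $u\neq w$. Every map $X^n\to E$ with convex fibres belongs to $\C$, and every injection $X^n\to N$ is a homomorphism. In particular, $\C$ is $2$-transitive.

Every tuple in $N$ is the image of a list of two-valued tuples in $X$ under such an injection: take the indicators of its values. By (b), $\C$ is therefore $2$-ample, and so it is rich.

We claim that $\rho\subseteq K_\C$. Only injective triples $(x,y,z)\in\rho$ need attention. Every map from the three unit vectors of $N^3$ to $N$ extends to a homomorphism. One can take a constant, an injective function of one coordinate, or an injection. So by (b) there is a homomorphism $g:N^3\to X$ with
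$$g(1,0,0)=x,\qquad g(0,1,0)=y,\qquad g(0,0,1)=z.$$
Put $b(1,0)=b(0,1)=0$ and $b(0,0)=1$, and let $b$ take distinct values $\geq2$ on the rest of $\NN^2$. Define $g'(s,t)=g(s,b(s,t),t)$.

Let $D$ be convex, and suppose that $g'^{-1}[D]$ has two points. Write $g^{-1}[D]=Q_1\times Q_2\times Q_3$. Either $b$ differs on the two points, or $x,z\in D$ and hence $y\in D$. In both cases $Q_2=\NN$, so $g'^{-1}[D]=Q_1\times Q_3$ is convex. By (a), $g'$ is a homomorphism. It sends the triples $(1,0,0)$ and $(0,0,1)$ to $(x,y,z)$. Composing with an injection $X\to N$ proves the claim.

Let $\C\subseteq\D\neq\OO$. A map $X^2\to E$ whose only nonsingleton fibre is $\{a\}\times X$ belongs to $\C$, and it is not affine for any abelian group. By Lemma~\ref{L:criterion}, $\D$ preserves a proper nearness. Applying injections $X\to E$ shows that this nearness contains all injective triples of $E$, so it is cyclic. By Lemma~\ref{L:cyclic}, $\D$ is rectangular.

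If $(x,y,z)\notin\rho$, some unary member of $\C$ collapses the convex hull of $\{x,z\}$ and nothing else. So $(x,y,z)\notin K_\D$. Hence $K_\D=\rho$, and $\D=\C$.
\end{proof}

\subsection{No cycles lead to trees}
If $R_1$ and $R_2$ are nearnesses, then $\exists v\,(R_1(x,v,z)\wedge R_2(v,y,z))$ defines a nearness containing both. So every clone has a largest invariant nearness, and it is symmetric in $x$ and $y$. The next proof uses the tree construction of \cite{ASSU81} and the two-component rule of Bryant and Steel \cite{BS95}.

\begin{lem}\label{L:trees}
If the largest invariant nearness $R$ of a clone is not cyclic, then it is the intersection of a nonempty family of relations $\tau_d$.
\end{lem}
\begin{proof}
Suppose that the graph of a finite set $F$ has exactly two components, with $x,y$ in one and $z$ in the other. We claim that $R(x,y,z)$. The images of $(x,y,z)$ under all homomorphisms $\varphi:(F,R)\to(X,R)$ form an invariant. It contains all triples $(u,u,v)$, since $\varphi$ may be constant on each component. If $\varphi(z)\in\{\varphi(x),\varphi(y)\}$, then the graph of $\varphi[F]$ is connected, so $\varphi$ is constant. Thus this invariant is a nearness, and the claim follows.

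Every finite set $F$ carries an ultrametric $d$ with $R\cap F^3\subseteq\tau_d$. To construct it, split $F$ into two nonempty unions of components, treat both parts by induction, and put them at a large constant distance.

Given $(x,y,z)\in F^3\setminus R$, we can also arrange that $(x,y,z)\notin\tau_d$. If $x$ and $y$ lie in different components, separate them in the first split. Otherwise, by the claim, some component contains none of $x,y,z$. Split it off and use induction.

These requirements concern only the linear preorder that $d$ induces on pairs. By K\"onig's lemma they can be met on all of $X$, and the resulting countable order of distances embeds into $\Q_{\geq0}$.
\end{proof}

\begin{lem}\label{L:ladder}
Let $\sigma\subseteq\tau_d$ be a nearness with a ladder over every finite set.
\begin{itemize}
\item[(i)] For $a\neq b$, every map $\{a,b\}^n\to X$ extends to a member of $\Pol\sigma$.
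\item[(ii)] Every nearness preserved by $\Pol\sigma$ is contained in $\tau_d$.
\item[(iii)] Every proper nearness preserved by $\Pol\sigma$ contains all dense triples of $\sigma$.
\end{itemize}
\end{lem}
\begin{proof}
Extend $d$ to $X^n$ by taking the maximum over the coordinates. Fix $p\in X^n$, a rational $r>0$, and a ladder $(w_q)$ over a finite set $F$. On the closed ball of radius $r$ around $p$, let $f$ be any $F$-valued map that is constant on open balls of radius $r$. Outside the closed ball, put $f(x)=w_{d(x,p)-r}$.

Then $f\in\Pol\sigma$. Indeed, let $(x,y,z)$ be coordinatewise in $\sigma$, with $f(x)\neq f(y)$. We have
$$d(x,z)>d(x,y)=\max\{r,d(x,p),d(y,p)\}.$$
So $d(z,p)=d(x,z)$, and $f(z)$ is a member of the ladder that comes after both $f(x)$ and $f(y)$.

For (i), take $p=(a,\dots,a)$ and $r=d(a,b)$. For the other parts, let $(x,y,z)$ be a triple of the given nearness with $x\neq y$, and take $n=1$, $p=x$ and $r=d(x,y)$. If $d(x,z)\leq r$, we can arrange that $f(x)\neq f(y)$ and $f(z)\in\{f(x),f(y)\}$, which is impossible. This proves (ii). Hence $d(x,z)>r$. After reindexing a ladder, $f$ sends $(x,y,z)$ to any given dense triple. This proves (iii).
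\end{proof}

\begin{lem}\label{L:max12}
Relations of type (12) have locally maximal clones.
\end{lem}
\begin{proof}
Let $\Pol\rho\subseteq\D\neq\OO$. By Lemma~\ref{L:ladder}(i), $\D$ is rich and preserves no relation of type (7). So its largest invariant nearness $R$ is proper. By Lemma~\ref{L:ladder}(ii), $R\subseteq\rho$. No relation $\tau_d$ is cyclic, so neither is $R$. By Lemma~\ref{L:trees}, $R$ is an intersection of relations $\tau_d$. By Lemma~\ref{L:ladder}(iii), each of them contains the dense triples of $\rho$, and hence contains $\rho$. So $R=\rho$.
\end{proof}

\begin{lem}\label{L:arboreal}
Let $\C$ be rich and locally maximal, and suppose that its largest invariant nearness $R$ is proper and not cyclic. Then for every finite $F$ there is $c$ with $F\times F\times\{c\}\subseteq R$. If $\C$ is artinian, then $R$ is of type (12).
\end{lem}
\begin{proof}
The first assertion follows from (B). It implies that arbitrarily long finite pieces of ladders exist over any pair. By Lemma~\ref{L:compact}, there is a ladder over some two-element set. By (B) again, there is one over every finite set.

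The dense triples form an invariant $\delta\subseteq R$, which contains a triple with $x\neq y$. It also contains every $(x,x,z)$: take $w_q=x$ for $q<1$ and $w_1=z$, and continue with a ladder over $\{x,z\}$. So $\delta$ is a proper nearness, and $\C=\Pol\delta$.

Final segments of ladders are again ladders, so every ladder for $R$ is a ladder for $\delta$. By Lemma~\ref{L:ladder}(ii), every $\tau_d$ containing $\delta$ contains $R$. Together with Lemma~\ref{L:trees}, this is the definition of type (12).
\end{proof}

\subsection{The list is complete}

\begin{proof}[Proof of Theorem~\ref{T:main}]
The twelve types give locally maximal clones by Lemmas \ref{L:max14}, \ref{L:maxslup}, \ref{L:max6}, \ref{L:max7}, \ref{L:max11} and \ref{L:max12}. Conversely, let $\C$ be artinian and locally maximal. By Lemma~\ref{L:criterion}, one of the lines of the following table applies. The first line that applies gives a nontrivial invariant $\rho$ of a listed type, and then $\C=\Pol\rho$.
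\begin{center}
\small
\begin{tabular}{lll}
The clone $\C$ & Type & Reference\\ \hline
omits a constant & (1)--(4) & Lemma~\ref{L:noconst}\\
preserves a S\l upecki relation & (5), (8)--(10) & Lemmas \ref{L:unique}, \ref{L:regular}, \ref{L:cocycle}\\
preserves a nontrivial partial order & (6) & (B)\\
preserves no proper nearness & (7) & Lemma~\ref{L:criterion}\\
preserves a cyclic nearness & (11) & Lemma~\ref{L:hamming}\\
preserves a proper nearness & (12) & Lemma~\ref{L:arboreal}
\end{tabular}
\end{center}
\end{proof}

The chain condition was used only in the last assertions of Lemmas \ref{L:noconst}, \ref{L:cocycle} and \ref{L:arboreal}. Omitting those assertions, we obtain the following.

\begin{thm}\label{T:general}
Every locally maximal clone on $X$ has the form $\Pol\rho$, where $\rho$ is of one of the types (1)--(12) or is one of the following:
\begin{itemize}
\item[$(4')$] an acyclic digraph in which every finite set has a common successor and a common predecessor;
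\item[$(10')$] an intersection of zero sets of cocycles over a prime field, of arity at least three;
\item[$(12')$] an intersection of relations $\tau_d$ such that every finite $F$ has some $c$ with $F\times F\times\{c\}\subseteq\rho$.
\end{itemize}
\end{thm}

These weaker conditions do not by themselves imply maximality. For example, $(\mathbb Z,<)$ satisfies $(4')$, but its clone is properly contained in the clone of $x+2\leq y$, as the map $x\mapsto2\lfloor x/2\rfloor$ shows. Whether they give any locally maximal clone outside the list of Theorem~\ref{T:main} remains open.

\begin{thebibliography}{99}

\bibitem{ASSU81}
A.~V. Aho, Y.~Sagiv, T.~G. Szymanski and J.~D. Ullman, \emph{Inferring a tree from lowest common ancestors with an application to the optimization of relational expressions}, SIAM J. Comput. \textbf{10} (1981), 405--421.

\bibitem{BC07}
M.~Bodirsky and H.~Chen, \emph{Oligomorphic clones}, Algebra Universalis \textbf{57} (2007), 109--125.

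\bibitem{BCP10}
M.~Bodirsky, H.~Chen and M.~Pinsker, \emph{The reducts of equality up to primitive positive interdefinability}, J. Symbolic Logic \textbf{75} (2010), 1249--1292.

\bibitem{BS95}
D.~Bryant and M.~Steel, \emph{Extension operations on sets of leaf-labelled trees}, Adv. in Appl. Math. \textbf{16} (1995), 425--453.

\bibitem{GP08}
M.~Goldstern and M.~Pinsker, \emph{A survey of clones on infinite sets}, Algebra Universalis \textbf{59} (2008), 365--403.

\bibitem{Gum79}
H.~P. Gumm, \emph{Algebras in permutable varieties: geometrical properties of affine algebras}, Algebra Universalis \textbf{9} (1979), 8--34.

\bibitem{KK13}
K.~A. Kearnes and E.~W. Kiss, \emph{The shape of congruence lattices}, Mem. Amer. Math. Soc. \textbf{222} (2013), no.~1046.

\bibitem{Qua81}
R.~W. Quackenbush, \emph{A new proof of Rosenberg's primal algebra characterization theorem}, Colloq. Math. Soc. J\'anos Bolyai \textbf{28} (1981), 603--634.

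\bibitem{Rom77}
B.~A. Romov, \emph{The Galois connection between the iterative Post algebras and relations on an infinite set}, Kibernetika (Kiev) \textbf{3} (1977), 62--64.

\bibitem{Ros70}
I.~G. Rosenberg, \emph{\"Uber die funktionale Vollst\"andigkeit in den mehrwertigen Logiken}, Rozpravy \v{C}eskoslovensk\'e Akad. V\v{e}d \textbf{80} (1970), 3--93.

\bibitem{RS82}
I.~G. Rosenberg and D.~Schweigert, \emph{Locally maximal clones}, Elektron. Informationsverarb. Kybernet. \textbf{18} (1982), 389--401.

\bibitem{RS00}
\bysame, \emph{Locally maximal clones II}, J. Autom. Lang. Comb. \textbf{5} (2000), 421--455.

\bibitem{RSz84}
I.~G. Rosenberg and L.~Szab\'o, \emph{Local completeness I}, Algebra Universalis \textbf{18} (1984), 308--326.

\bibitem{Sze86}
\'A.~Szendrei, \emph{Clones in universal algebra}, Les Presses de l'Universit\'e de Montr\'eal, 1986.

\end{thebibliography}
\end{document}
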